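\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\bH}{\mathbf H}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}
\title[Positive mass with positive cosmological constant]{Positive mass and rigidity for initial data sets with positive cosmological constant}
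\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a sharp fill-in inequality for compact initial data sets which satisfy the dominant energy condition with a positive cosmological constant and are bounded by a round sphere that is small compared with the cosmological horizon. It follows that data which are Schwarzschild--de Sitter near such a sphere have nonnegative mass, and that the mass vanishes only for spacelike hypersurfaces of de Sitter space. The results hold in every dimension $n\geq3$, with no spin assumption and no restriction on the second fundamental form or on interior horizons. The proof uses an elliptic system for a lapse, a shift, and a conformal factor.
\end{abstract}

\maketitle

\section{Introduction}

The positive mass theorem has local forms which bound the mean curvature of a boundary in terms of its intrinsic geometry, whatever lies inside. For initial data sets, such bounds were proved by Liu and Yau \cite{LY} and recently by Raulot \cite{Raulot} and Chow \cite{Chow}. Their model is Minkowski space. When the cosmological constant is positive, the model is de Sitter space. Abbott and Deser \cite{AD} found that small fluctuations inside the cosmological horizon have positive Killing energy, but the counterexamples to Min-Oo's conjecture \cite{BMN} show that the nonlinear statement fails near the horizon. In this paper, we prove positivity and rigidity for arbitrary initial data at all scales below a dimensional constant.

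Let $(M^n,g,k)$ be an initial data set with boundary $\Sigma$, outward unit normal $\nu$, and mean curvature $H$. Put
\[
\mu=\tfrac12\bigl(R_g+(\tr k)^2-|k|^2\bigr),\qquad J=\dv k-d\tr k.
\]
We normalize de Sitter space to have curvature one. The dominant energy condition is then
\begin{equation}\label{eq:dec}
\mu\geq|J|+\tfrac12n(n-1).
\end{equation}
If $H>|\tr_\Sigma k|$, we write
\[
|\bH|=\sqrt{H^2-(\tr_\Sigma k)^2},\qquad \vartheta=\operatorname{artanh}\frac{\tr_\Sigma k}{H},\qquad \omega=k(\nu,\cdot)|_{T\Sigma}-d\vartheta.
\]
Thus $|\bH|$ is the norm of the spacetime mean curvature vector, and $\omega$ is the connection form of the normal bundle in the frame determined by that vector. Neither changes when the slice is boosted along $\Sigma$.

\begin{theorem}\label{thm:fill}
For every $n\geq3$ there is $r_n\in(0,1)$ with the following property. Let $(M^n,g,k)$ be a compact connected oriented initial data set satisfying \eqref{eq:dec}. Suppose that $\Sigma$ is isometric to the round sphere of radius $r\leq r_n$ and that $H>|\tr_\Sigma k|$. Then
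\[
\min_\Sigma\bigl(|\bH|-|\omega|\bigr)\leq(n-1)\sqrt{r^{-2}-1}.
\]
\end{theorem}

Every spacelike hypersurface of de Sitter space bounded by a symmetry sphere gives equality. For spin data with round boundary, \cite[Theorem~1.1]{Chow} gives $\min_\Sigma|\bH|\leq(n-1)/r$, a bound that does not detect the cosmological constant. That theorem allows any boundary metric and has no term $|\omega|$. We do not know whether the same generality is possible here.

The Schwarzschild--de Sitter metric of mass $m$ is
\[
-V_m^2\,dt^2+V_m^{-2}\,dr^2+r^2g_{S^{n-1}},\qquad V_m^2=1-r^2-2mr^{2-n}.
\]
Up to normalization, $m$ is its Abbott--Deser energy.

\begin{theorem}\label{thm:mass}
Let $(M^n,g,k)$, $n\geq3$, be a compact connected oriented initial data set satisfying \eqref{eq:dec}. Suppose that near $\Sigma$ the data are induced on a spacelike hypersurface of the Schwarzschild--de Sitter spacetime of mass $m$, where $\Sigma=\{t=0,\ r=r_0\}$, $r_0<r_n$, $V_m^2(r_0)>0$, and $\nu$ points towards increasing $r$. Then $m\geq0$.

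Equality holds if and only if $(M,g,k)$ embeds as a spacelike hypersurface of de Sitter space.
\end{theorem}

In particular, one cannot insert matter or radiation into a small region of de Sitter space without changing the exterior.

\begin{corollary}\label{cor:closed}
Let $(M^n,g,k)$ be a closed connected oriented initial data set satisfying \eqref{eq:dec}. Suppose that it contains a region on which $k=0$ and which is isometric to the complement of a geodesic ball of radius less than $\arcsin r_n$ in the unit sphere. Then $(M,g,k)$ is a Cauchy hypersurface of de Sitter space.
\end{corollary}

By \cite{BMN}, some restriction on the radius is necessary. Our constant $r_n$ is not explicit.

For $k=0$ these questions concern metrics with $R_g\geq n(n-1)$. Brendle and Marques \cite{BM} proved that suitable caps are rigid among nearby metrics, and Gong and Wei \cite{GW} extended this to all caps smaller than a hemisphere. The global problem, raised in \cite{QY}, was recently solved for small caps by Zhang and Zhao \cite{ZZ}. Their theorem is the closest predecessor of ours. It implies the time-symmetric case of our results, for which we claim no novelty. For general $k$, energies associated with the expanding flat slicing are studied in \cite{ALP,KT,LXZ}, and a quasi-local energy with de Sitter reference is defined in \cite{CWY}. To our knowledge, neither positivity nor rigidity in Theorem~\ref{thm:mass} was known for general $k$ in any dimension.

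The Jang equation used in \cite{LY,Raulot} compares the data with a product spacetime, so it is not sharp on de Sitter slices. Following Bray and Khuri \cite{BK}, we instead regard $(M,g)$ as a graph in a static spacetime with an unknown potential. The main ingredient is a new choice of equations. If $u$ and $Y$ are the lapse and shift of the static Killing field, we require
\[
\dv Y=u\tr k,\qquad \dv\bigl(\nabla u-k(Y)\bigr)=-Fu.
\]
These equations force the static spacetime to have scalar curvature at least $n(n-1)+2F$. A third equation determines both $F$ and a conformal factor. The outcome is a Riemannian metric with scalar curvature at least $n(n-1)$ and no loss of total boundary mean curvature, up to controlled errors. The first equation resembles that of spacetime harmonic functions \cite{HKK}. The ideas of coupling a warped graph to a conformal factor, and of enforcing a lower bound by a penalty term, come from the work on the spacetime Penrose inequality in \cite{OAI}.

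Horizons appear in the new metric as long necks, behind which nothing is known. We therefore need the Riemannian inequality in an integral form and for shielded manifolds, in the sense of \cite{LUY}. This does not follow from the statement of \cite{ZZ}, so we prove it directly.

In Section~\ref{sec:boundary}, we prove a weighted version of the Shi--Tam inequality. In Section~\ref{sec:harmonic}, we use it to control harmonic coordinates and derive the Riemannian inequality. Section~\ref{sec:system} solves the lapse-shift system. Section~\ref{sec:main} proves Theorems~\ref{thm:fill} and~\ref{thm:mass} and Corollary~\ref{cor:closed}.

\section{The weighted boundary estimate}\label{sec:boundary}

Manifolds are compact, connected, and oriented, of dimension at least three. We write $\|\cdot\|_{\tr}$ for the sum of the singular values, $B$ for the closed unit ball in $\R^n$, and $c_n=2(n-1)/(n-2)$. We use the following theorem of Wang, Wang, Xie, and Zhu \cite[Theorem~2.1]{WWXZ}. Its spin case is contained in \cite[Theorem~1.3]{Chow}, and that case suffices for this paper when $M$ is spin.

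\begin{theorem}\label{thm:WWXZ}
If $(M^n,g)$ has $R>0$ and a smooth map $N:\partial M\to S^{n-1}$ satisfies $H>\|dN\|_{\tr}$, then $\deg N=0$.
\end{theorem}

\begin{lemma}\label{lem:form}
Let $N:\Sigma\to S^{n-1}$ have nonzero degree, and let $X:M\to\R^n$ be smooth. Then
\[
Q(\zeta)=\int_M|d\zeta|^2+\Bigl(\frac R4+|X|^2-\|dX\|_{\tr}\Bigr)\zeta^2+\int_\Sigma\Bigl(\frac{H-\|dN\|_{\tr}}2+\langle X,N\rangle\Bigr)\zeta^2
\]
is not positive definite on $H^1(M)$.

The same holds if $M$ consists of two smooth pieces $M^\pm$ glued isometrically along a boundary component $\Gamma$, provided that we add
\[
\int_\Gamma\Bigl(\frac{H^--H^+}2-|X^+-X^-|\Bigr)\zeta^2.
\]
Here $H^\pm$ are computed with the normal pointing into $M^+$.
\end{lemma}

\begin{proof}
Suppose that $Q$ is positive definite, hence coercive.

\step1 Let $X=0$. The form remains coercive if we multiply the gradient term by $\frac{n-1}{n-2}$ and replace $\|dN\|_{\tr}$ by a slightly larger smooth function. If $\zeta>0$ is a first eigenfunction of the new form, then $\zeta^{4/(n-2)}g$ contradicts Theorem~\ref{thm:WWXZ}.

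\step2 For general $X$, let $Q_j$ be the form in which $|X|^2$ is multiplied by $(j-1)/j$. Fix $j\geq2$ so that $Q_j$ is coercive. Extend $M$ and $X$ slightly beyond $\Sigma$. Let $t$ be the signed distance from $\Sigma$, positive outside, and extend $N$ to be constant along normal geodesics.

Choose a smooth closed convex set $K\subset\R\times\R^j$ which agrees with $\R\times B^j$ on $\{t\leq0\}$ and for which $K_+=K\cap\{t\geq0\}$ is compact. Let $(\nu_0,\nu')$ be its outward normal and $H_K$ its mean curvature. Give
\[
M_\epsilon=(M\times\epsilon B^j)\cup\{(x,w):(t(x),w)\in\epsilon K_+\}
\]
the product metric. On $\partial M_\epsilon$, put
\[
N_\epsilon=\Xi/|\Xi|,\qquad \Xi=(\nu_0N+2\epsilon X/j,\ \nu').
\]
Then $\deg N_\epsilon=\pm\deg N$ and $\|dN_\epsilon\|_{\tr}\leq\|d\Xi\|_{\tr}/|\Xi|$.

On $M\times\epsilon S^{j-1}$, the mean curvature is $(j-1)/\epsilon$ and $\|d\Xi\|_{\tr}=(j-1)/\epsilon+2\epsilon\|dX\|_{\tr}/j$. Hence
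\[
H_{\partial M_\epsilon}-\|dN_\epsilon\|_{\tr}\geq\frac{2\epsilon}j\Bigl(\frac{j-1}j|X|^2-\|dX\|_{\tr}\Bigr)-C\epsilon^3.
\]
On the rest of the boundary, the mean curvature is $H_K/\epsilon+\nu_0H+O(\epsilon)$, while convexity gives $\|d\Xi\|_{\tr}\leq H_K/\epsilon+\nu_0\|dN\|_{\tr}+C\epsilon$. Hence
\[
H_{\partial M_\epsilon}-\|dN_\epsilon\|_{\tr}\geq\nu_0\Bigl(H-\|dN\|_{\tr}+\frac2jH_K\langle X,N\rangle\Bigr)-C\epsilon.
\]
On $\partial K\cap\{t\geq0\}$, the divergence theorem gives $\int\nu_0=|B^j|$ and $\int\nu_0H_K=j|B^j|$.

For $\zeta\in H^1(M_\epsilon)$, let $\bar\zeta\in H^1(M)$ be its average over $\epsilon B^j$. Put $I=(\epsilon^j|B^j|)^{-1}\int|d\zeta|^2$, so that $I\geq\int_M|d\bar\zeta|^2$. Let $Q_\epsilon$ be the form of $(M_\epsilon,N_\epsilon)$ with $X=0$. The Poincar\'e and trace inequalities on $B^j$ and $K_+$ yield
\[
(\epsilon^j|B^j|)^{-1}Q_\epsilon(\zeta)\geq Q_j(\bar\zeta)+I-\int_M|d\bar\zeta|^2-C\sqrt\epsilon\Bigl(I+\int_M\bar\zeta^2\Bigr).
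\]
Thus $Q_\epsilon$ is positive definite for small $\epsilon$, contrary to Step~1.

\step3 For a glued manifold, we smooth the corner in the spirit of \cite{Miao}. In Fermi coordinates, extend the two metrics smoothly across $\Gamma$ as $dt^2+\gamma_t^\pm$, and write $\gamma_t^+-\gamma_t^-=t\gamma'_t$. Fix a smooth convex function $\varpi$ with $\varpi(s)=\max(s,0)$ for $|s|\geq1$. The smooth metrics $g_\epsilon=dt^2+\gamma_t^-+\epsilon\varpi(t/\epsilon)\gamma'_t$ converge uniformly to $g$ and have bounded first derivatives. On $\{|t|\leq\epsilon\}$,
\begin{equation}\label{eq:corner}
R_{g_\epsilon}=2(H^--H^+)\,\epsilon^{-1}\varpi''(t/\epsilon)+O(1).
\end{equation}
The map $X_\epsilon=X^-+\varpi'(t/\epsilon)(X^+-X^-)$ satisfies $\|dX_\epsilon\|_{\tr}\leq|X^+-X^-|\,\epsilon^{-1}\varpi''(t/\epsilon)+O(1)$. So the form of $(g_\epsilon,X_\epsilon)$ is at least $Q(\zeta)-o(1)\|\zeta\|_{H^1}^2$, contrary to Step~2.
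\end{proof}

We call $(M,g)$ a \emph{$b$-collared fill-in} if the following hold:
\begin{itemize}
\item[(i)] There is an isometry $N:\Sigma\to S^{n-1}$, and $H\geq1/b$.
\item[(ii)] The map $N^{-1}$ extends to a collar $S^{n-1}\times[0,1]\to M$ in which $g$ and $g^{-1}$ have $C^1$ norm at most $b$.
\end{itemize}
The \emph{half collar} is $S^{n-1}\times[0,\frac12]$. We say that $(M,g)$ is \emph{$T$-shielded} if $R\geq1/T$ within distance $T$ of $\Sigma$. In this section and the next, constants depend only on $n$ and $b$, and $T$ is larger than such a constant. Put
\[
m=\int_\Sigma(n-1-H),\qquad m^*=m+\Vol(M)/T.
\]

\begin{proposition}\label{prop:ST}
Let $(M,g)$ be a $T$-shielded $b$-collared fill-in. Then $m\geq0$. If $Z:M\to\R^n$ is smooth and is pointwise a multiple of $N$ on $\Sigma$, then
\[
\int_\Sigma\langle Z,N\rangle\leq\int_M\|dZ\|_{\tr}+Cm^*\Bigl(\sup_M|Z|+\sup_{\text{half collar}}|dZ|\Bigr).
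\]
\end{proposition}

\begin{proof}
There is a smooth function $\sigma\geq0$, vanishing within distance $T/2$ of $\Sigma$, such that
\begin{equation}\label{eq:shield}
R/4+\sigma^2-|d\sigma|\geq0\quad\text{on }M.
\end{equation}
Indeed, a solution of $2\sigma'=\sigma^2+1/(4T)$ goes from $0$ to $\infty$ in time $2\pi\sqrt T$. We can therefore take a function of a smoothed distance which is a large constant beyond distance $T$.

\step1 We claim that for each $b'$ there is $\xi_0>0$ with the following property. Let $0\leq\xi\leq\xi_0$. Let $P\geq1$ be smooth with $P=1$ on $\Sigma$. Let $Z$ be supported within distance $T/2$ of $\Sigma$, with $Z=zN$ and $z\leq\xi$ on $\Sigma$. Suppose that
\[
-\Delta P\geq2\|dZ\|_{\tr},\qquad 0<\mathcal H:=H+\partial_\nu P+2z-2\xi\leq b'.
\]
Then $\int_\Sigma(n-1-2\xi-\mathcal H)\geq0$.

Suppose not. As in \cite{Bartnik,ST}, attach $[1,r_1]\times S^{n-1}$ with a metric $v^2dr^2+r^2g_{S^{n-1}}$. On this annulus, put $P=1-2\xi(r-1)$, $Z=\xi\theta$, and $N=\theta$, where $\theta\in S^{n-1}$. We choose $r_1$ below and set $\xi_0=1/(20r_1)$. Then $a=(r^{n-1}P)'$ is increasing and comparable to $r^{n-2}$. The equation $-\Delta P+\frac12RP=2\|dZ\|_{\tr}$ on the annulus reads
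\[
a\,\partial_rv=r^{n-3}P\,v^2\Delta_{S^{n-1}}v-\tfrac12a'\,v(v^2-1).
\]
We solve it with $v(1)=(n-1-2\xi)/\mathcal H$. By the maximum principle, $a(1-v^{-2})$ stays between its initial extrema. So the solution exists, $|1-v^{-2}|\leq C(b')r^{2-n}$, and $\frac12\leq v\leq2$ for $r\geq r_*(n,b')$. Define
\[
m(r)=a\int_{S^{n-1}}\Bigl(1-\frac1v\Bigr),\qquad L(r)=a\int_{S^{n-1}}\frac{(v-1)^2}v.
\]
Integration by parts gives
\[
m'=-\frac{a'}{2a}L,\qquad L'\leq a'\int_{S^{n-1}}\Bigl(1-\frac{(v+1)^2}2\Bigr)\frac{(v-1)^2}v.
\]
Thus $L$ is nonincreasing for $r\geq r_*$. Since $m(1)<0$ by assumption,
\begin{equation}\label{eq:gain}
-m(r_1)>\tfrac12L(r_1)\log\bigl(a(r_1)/a(r_*)\bigr).
\end{equation}

Apply Lemma~\ref{lem:form} to the glued manifold with $X=Z/P+\sigma e_1$ and $\zeta=\sqrt P\chi$. We have $Z\sigma=0$ and
\[
\frac{|dP|^2}{4P}+\frac{|Z|^2}P-P\|d(Z/P)\|_{\tr}\geq\frac{(|Z|-|dP|/2)^2}P-\|dZ\|_{\tr}.
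\]
After integrating $\frac12\langle dP,d\chi^2\rangle$ by parts, the interior potential is nonnegative by \eqref{eq:shield} and the conditions on $P$. The interface term vanishes by the choice of $v(1)$. Hence
\[
2Q(\zeta)\geq\int2P|d\chi|^2+\int_{S^{n-1}}h\chi^2,\qquad h=a\Bigl(\frac1v-1\Bigr),
\]
where the last integrand is evaluated at $r=r_1$. There we have
\[
\int h=-m(r_1),\qquad \int h^2\leq2aL(r_1),\qquad |h|\leq C(b')\,a\,r_1^{2-n}.
\]
Let $\bar\chi$ be the mean of $\chi$ at $r_1$. For $r_1\geq2r_*$, the trace Poincar\'e inequality on $[r_1/2,r_1]\times S^{n-1}$ gives $\int P|d\chi|^2\geq c\,a(r_1)\int_{S^{n-1}}(\chi-\bar\chi)^2$, with $c=c(n)$. For large $r_1$, we obtain
\[
2Q(\zeta)\geq\int P|d\chi|^2+\bigl(-m(r_1)-C(n)L(r_1)\bigr)\bar\chi^2.
\]
By \eqref{eq:gain}, $Q$ is positive definite if $r_1=r_1(n,b')$ is large. This contradiction proves the claim. The case $P=1$, $Z=0$, $\xi=0$ gives $m\geq0$.

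\step2 Normalize $Z$ so that the sum of the two suprema is one. Cutting $Z$ off between distances $T/4$ and $T/2$ increases $\int\|dZ\|_{\tr}$ by at most $C\Vol(M)/T$. We may then assume that $\int\|dZ\|_{\tr}\leq|\Sigma|$, since otherwise there is nothing to prove.

Let $F\geq\|dZ\|_{\tr}$ be a smooth approximation, and solve $-\Delta\tau=2F$ with $\tau=0$ on $\Sigma$. Then $\tau\geq0$ and $\int_\Sigma|\partial_\nu\tau|\leq C$. On the half collar, $\tau$ is the sum of a function with bounded $C^1$ norm and a nonnegative harmonic function vanishing on $\Sigma$. The Harnack inequality and the Hopf lemma give $|\partial_\nu\tau|\leq C$.

For a fixed small $\xi>0$, Step~1 therefore applies to $P=1+\xi\tau$ and $\xi Z$. It gives $\int_\Sigma\langle Z,N\rangle\leq\int_MF+m/(2\xi)$.
\end{proof}

\section{Harmonic coordinates and the Riemannian inequality}\label{sec:harmonic}

Let $(M,g)$ be a $T$-shielded $b$-collared fill-in, and let $y:M\to B$ be the harmonic extension of $N$. Put
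\[
A=(\langle dy_i,dy_j\rangle)_{i,j},\qquad E=\sqrt A-I,\qquad \cD=\int_M|E|^2.
\]
In this section, $\nabla$ and $\Delta_0$ are Euclidean operators, and a colon denotes contraction of matrices. For a function $\phi$ and a symmetric matrix field $\Psi$ on $B$, define
\[
\cM(\phi)=\int_M\phi(y)-\int_B\phi,\qquad \cS(\Psi)=\int_M\Psi(y):(A-I).
\]
We call a field \emph{radial} if it is smooth and $O(n)$-equivariant. Let $\|\cS\|$ be the supremum of $|\cS(\Psi)|$ over radial $\Psi$ with $\|\Psi\|_{C^{1,1/2}}\leq1$. Finally, put
\[
\alpha=\cM(n)+\cS(I)=\int_M|dy|^2-n|B|,\qquad \beta=\cM(n),\qquad \cE=|\alpha|+|\beta|+m^*.
\]

We use two elementary facts. First,
\begin{equation}\label{eq:AI}
A-I=2\sqrt A\,E-E^2,\qquad |A-I|\leq2|dy||E|+|E|^2.
\end{equation}
Second, since $\Delta|y|^2=2|dy|^2$ and $|y|\leq1$, integration by parts gives
\begin{equation}\label{eq:hardy}
\int_M\eta^2|dy|^2\leq4\int_M|d\eta|^2\qquad\text{if }\eta|_\Sigma=0.
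\end{equation}

The functionals $\cM$ and $\cS$ are of first order in the deviation from the flat ball, whereas $m$ is of second order. On radial fields, they nevertheless obey the following bound.

\begin{proposition}\label{prop:flat}
We have $\cE\leq C(m^*+\beta_+)$, and in particular $\beta\geq-Cm^*$. Moreover, $\cD+\|\cS\|\leq C\cE$, and $|\cM(\phi)|\leq C\cE\sup|\phi|$ for radial $\phi$.
\end{proposition}

\begin{proof}
\step1 Elliptic estimates bound $dy$ on the half collar. Since $|E|^2=|dy|^2-2\|dy\|_{\tr}+n$, Proposition~\ref{prop:ST} with $Z=y$ gives
\begin{equation}\label{eq:D}
0\leq\cD\leq\alpha+\beta+Cm^*\leq C\cE.
\end{equation}

\step2 Let $p\in B$ with $|p|=\varepsilon$ small. Let $\Phi_p$ be a M\"obius automorphism of $B$ with conformal factor
\[
\varrho=\frac{1-|p|^2}{1-2p\cdot x+|p|^2|x|^2}.
\]
The function $f_p=\varrho^{(n-2)/2}=1+(n-2)p\cdot x+O(\varepsilon^2)$ is harmonic. Let $\varphi_p$ be the harmonic function on $M$ with boundary values $f_p\circ N$. It is $C\varepsilon$-close to $1$ on $M$, and also in $C^1$ on the half collar. Thus $g_p=\varphi_p^{4/(n-2)}g$ is a $T/C$-shielded $C$-collared fill-in, with boundary isometry $\Phi_p\circ N$. Its mass $m_p$ is nonnegative by Proposition~\ref{prop:ST}.

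The function $\eta=\varphi_p-f_p(y)$ vanishes on $\Sigma$ and satisfies
\[
\Delta\eta=-\nabla^2f_p(y):(A-I).
\]
Subtracting the affine part of $f_p$ shows that $|\eta|\leq C\varepsilon^2$. By \eqref{eq:AI} and \eqref{eq:hardy},
\[
\int|\eta||A-I|\leq4\|d\eta\|_{L^2}\sqrt\cD+C\varepsilon^2\cD.
\]
We also have $\int|d\eta|^2\leq C\varepsilon^2\int|\eta||A-I|$ and $n\leq2|dy|^2+2|E|^2$. Therefore
\begin{equation}\label{eq:eta}
\int_M|d\eta|^2+\eta^2\leq C\varepsilon^4\cD,\qquad \int_M|\eta||A-I|\leq C\varepsilon^2\cD.
\end{equation}
The conformal transformation law gives $m_p=(n-1)|\Sigma|-\int_\Sigma Hf_p^2-c_n\int_M|d\varphi_p|^2$, and this expression vanishes for the flat ball. Since $\int|d\varphi_p|^2=\int|d(f_p\circ y)|^2-\int|d\eta|^2$, we obtain
\begin{equation}\label{eq:mp}
m_p=\int_\Sigma(n-1-H)f_p^2-c_n\Bigl(\cM(|\nabla f_p|^2)+\cS(\nabla f_p\otimes\nabla f_p)-\int_M|d\eta|^2\Bigr).
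\end{equation}

\step3 Write $f=f_p$. Let $G$ be a smooth function on $B$ vanishing on $\partial B$. Its Hessian in the flat metric $\varrho^2\delta$ is
\[
\Psi_G=\nabla^2G-2\nabla\log\varrho\odot\nabla G+(\nabla\log\varrho\cdot\nabla G)I,
\]
where $\odot$ is the symmetrized product. Put $\mathcal J=f^2\tr\Psi_G=\dv(f^2\nabla G)=f\Delta_0(fG)$. We claim that if $\Psi_G\geq0$, then
\begin{equation}\label{eq:test}
\cM(\mathcal J)+\cS\bigl(\tfrac12f^2\Psi_G-c_nGf\nabla^2f\bigr)\geq-C\|G\|_{C^2}(m_p+\cE).
\end{equation}

Assume $\|G\|_{C^2}\leq1$. Apply Proposition~\ref{prop:ST} to $g_p$ and $Z=\nabla(G\circ\Phi_p^{-1})\circ\Phi_p\circ y$. The boundary integral equals $\int_B\mathcal J$. With respect to $g$, the Cauchy--Schwarz inequality gives
\[
\|dZ\|_{\tr}=\varrho^{-1}\|\Psi_G\,dy\|_{\tr}\leq\tfrac12\varrho^{-1}(\tr\Psi_G+\Psi_G:A).
\]
Evaluating fields on $B$ at $y$ and using \eqref{eq:eta}, we obtain
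\begin{align*}
\int_B\mathcal J&\leq\int_M(1+\eta/f)^{c_n}\bigl(\mathcal J+\tfrac12f^2\Psi_G:(A-I)\bigr)+C(m_p+\cE)\\
&\leq\int_M\mathcal J+\cS(\tfrac12f^2\Psi_G)+c_n\int_M\eta\,\Delta_0(fG)+C(m_p+\cE).
\end{align*}
By \eqref{eq:eta}, replacing $\Delta_0(fG)$ by $\Delta((fG)\circ y)$ costs at most $C\cD$. Both $\eta$ and $G(y)$ vanish on $\Sigma$, so Green's formula turns the resulting integral into $-\cS(fG\nabla^2f)$. This proves \eqref{eq:test}.

\step4 Take $p=0$, and let $G_*=\frac12(|x|^2-1)$. For $G=G_*$, the left side of \eqref{eq:test} is $\frac12(\alpha+\beta)$. Applying \eqref{eq:test} to $C\|G\|_{C^2}G_*\pm G$ gives
\[
|\cM(\Delta_0G)+\tfrac12\cS(\nabla^2G)|\leq C\|G\|_{C^2}\cE.
\]
If $G$ is radial, integrating $\Delta(G\circ y)$ gives $\cM(\Delta_0G)+\cS(\nabla^2G)=G'(1)\alpha$. Every radial $\phi$ equals $\Delta_0G$ for a radial $G$ with $\|G\|_{C^2}\leq C\sup|\phi|$. Hence, for radial $\phi$ and $G$,
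\begin{equation}\label{eq:hess}
|\cM(\phi)|\leq C\cE\sup|\phi|,\qquad |\cS(\nabla^2G)|\leq C\cE\sup|\nabla^2G|.
\end{equation}

Let $\Av$ denote the average over $|p|=\varepsilon$. The function $\Av f_p^2$ is constant on $\partial B$, and $\Av\nabla f_p\otimes\nabla f_p=\frac{(n-2)^2}n\varepsilon^2I+O(\varepsilon^3)$ in $C^2$. By \eqref{eq:mp}, there is $c>0$ such that
\begin{equation}\label{eq:av}
0\leq\Av m_p\leq Cm-c\varepsilon^2\alpha+C\varepsilon^3(\cE+\|\cS\|).
\end{equation}

\step5 We show that $\|\cS\|\leq C\cE$. Let $\Psi$ be radial with $\|\Psi\|_{C^{1,1/2}}\leq1$. Write $\dv\Psi=\nabla\psi$ with $\psi$ radial, and put $h=(\tr\Psi-\psi)/(n-1)$. Choose the additive constant in $\psi$ so that $\int_Bh=0$. Then $\|h\|_{C^{1,1/2}}\leq C$. Let $G$ be radial with $\Delta_0G=\tr\Psi-nh$. The radial field $\Psi-\nabla^2G-hI$ is trace free and divergence free, so it is a multiple of $|x|^{-n-2}(nx\otimes x-|x|^2I)$. Being bounded, it vanishes. By \eqref{eq:hess}, it remains to estimate $\cS(hI)$.

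Let $W$ be the radial vector field with $\dv W=h$. It vanishes on $\partial B$, and $\|W\|_{C^{2,1/2}}\leq C$. For a small fixed $c'>0$ and small $\varepsilon$, inequality \eqref{eq:test} applies to
\[
G=G_*\pm c'\varepsilon^{-1}p\cdot W.
\]
Since $\nabla\log\varrho=2p+O(\varepsilon^2)$ and $\nabla^2f=O(\varepsilon^2)$, we have
\[
\tfrac12f^2\Psi_G-c_nGf\nabla^2f=\operatorname{sym}\nabla\bigl(\tfrac12f^2\nabla G-nGp\bigr)+(p\cdot\nabla G)I+O(\varepsilon^2),
\]
with the error measured in $C^{1,1/2}$.

Now average over $p$. The first term becomes the derivative of a radial vector field, hence the Hessian of a radial function. The second becomes $\pm c'\varepsilon hI/n$. Thus \eqref{eq:test}, \eqref{eq:hess}, and \eqref{eq:av} give $\varepsilon|\cS(hI)|\leq C\cE+C\varepsilon^2\|\cS\|$. It follows that $\|\cS\|\leq C\cE/\varepsilon+C\varepsilon\|\cS\|$. Since $\|\cS\|$ is finite, a fixed small $\varepsilon$ gives $\|\cS\|\leq C\cE$.

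\step6 Inequality \eqref{eq:av} now gives $\alpha\leq C\varepsilon\cE+C\varepsilon^{-2}m$ for all small $\varepsilon$. By \eqref{eq:D}, $\cE\leq2\alpha_++2\beta_++Cm^*$. Choosing $\varepsilon$ small once more proves the proposition.
\end{proof}

\begin{theorem}\label{thm:riem}
For every $b$ there is $\kappa_0=\kappa_0(n,b)\in(0,\frac12)$ with the following property. Let $(M_j,g_j)$ be $b$-collared fill-ins with bounded volumes. Suppose that $R_{g_j}\geq n(n-1)\kappa_j$ within distance $T_j$ of the boundary, where $T_j\to\infty$ and $\kappa_j\to\kappa_\infty\in(0,\kappa_0]$. Then
\[
\limsup_j\int_{\partial M_j}H_{g_j}\leq(n-1)\sqrt{1-\kappa_\infty}\,|S^{n-1}|.
\]
\end{theorem}

\begin{proof}
Fix $0<\kappa<\kappa_\infty$ and $0<\epsilon<1$, put $q=n(n-2)\kappa/4$, and drop the index $j$. Solve
\[
\Delta w=q(w-\epsilon)\quad\text{on }M,\qquad w=1\quad\text{on }\Sigma.
\]
Then $\epsilon\leq w\leq1$. The metric $\tilde g=w^{4/(n-2)}g$ has mean curvature $H+c_n\partial_\nu w\geq H$, and it is $C$-collared by boundary estimates for $w$. Within $g$-distance $T_j$ of $\Sigma$, its scalar curvature is at least $n(n-1)(\kappa_j-\kappa)$ for large $j$. So $\tilde g$ is $T$-shielded with $T\to\infty$. We apply Proposition~\ref{prop:flat} to $\tilde g$, and compute with $\tilde g$ from now on. Note that $m^*=m+o(1)$.

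The function $\ell=-\log w\geq0$ satisfies
\[
-\Delta\ell=|d\ell|^2+qe^{4\ell/(n-2)}(1-\epsilon/w).
\]
The integral of the term containing $\epsilon$ is at most $q\epsilon\Vol_g(M)$ in absolute value. Write $\kappa=4t^2/(1+t^2)^2$ with $t$ small, and define on $B$
\[
\ell_0=\frac{n-2}2\log\frac{1+t^2}{1+t^2|x|^2},\qquad \zeta=e^{2\ell_0}\,\frac{1+t^2}{1-t^2}\cdot\frac{1-t^2|x|^2}{1+t^2|x|^2}.
\]
The metric $e^{4\ell_0/(n-2)}\delta$ is the model cap of curvature $\kappa$. We have $\zeta=1$ on $\partial B$, and $\ell_0$ and $\zeta-1$ are $O(\kappa)$ with their derivatives. Let $U$ be radial with $\nabla U=2\zeta\nabla\ell_0-\nabla\zeta$. Direct differentiation gives
\begin{equation}\label{eq:U}
\Delta_0U=n\kappa\,\zeta e^{4\ell_0/(n-2)},\qquad \nabla^2U=\kappa I+O(\kappa^2).
\end{equation}

Put $\mathcal F=\int_\Sigma\partial_\nu w$ and $\theta=\ell-\ell_0(y)$. Multiply the equation for $\ell$ by $\zeta(y)$ and integrate. By convexity of the exponential and \eqref{eq:U},
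\begin{align*}
\mathcal F+C\epsilon\Vol_g(M)\geq{}&\int_M\Bigl(q\zeta e^{4\ell_0/(n-2)}+(\zeta\nabla\ell_0\otimes\nabla\ell_0-\nabla\zeta\odot\nabla\ell_0):A\Bigr)\\
&+\int_M\Bigl(\zeta|d\theta|^2+\langle d(U\circ y),d\theta\rangle+\theta\,\Delta_0U\Bigr).
\end{align*}
For the model cap, the first integral equals its flux $\mathcal F_0$, which satisfies $c_n\mathcal F_0=(n-1)(1-\sqrt{1-\kappa})|S^{n-1}|$. By Proposition~\ref{prop:flat}, the first integral is therefore $\mathcal F_0+q\beta/n+O(\kappa^2\cE)$.

The second integral equals $\int\zeta|d\theta|^2-\theta\,\nabla^2U:(A-I)$. We have $\nabla^2U\geq0$ and $\theta\geq-C\kappa$. By \eqref{eq:AI} and \eqref{eq:hardy}, this integral is at least
\[
\tfrac12\|d\theta\|_{L^2}^2-C\kappa\|d\theta\|_{L^2}\sqrt\cD-C\kappa^2\cD\geq-C\kappa^2\cE.
\]
Since $\beta\geq\beta_+-Cm^*$ and $\cE\leq C(m^*+\beta_+)$, for small $\kappa_0$ we conclude that
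\[
\mathcal F\geq\mathcal F_0-C\kappa m^*-C\epsilon\Vol_g(M).
\]
Consequently,
\[
(n-1)\sqrt{1-\kappa}\,|S^{n-1}|-\int_\Sigma H_g=m+c_n(\mathcal F-\mathcal F_0)\geq(1-C\kappa)m-o(1)-C\epsilon\Vol_g(M).
\]
We have $m\geq0$ and may assume $C\kappa_0\leq1$. Let $j\to\infty$, then $\epsilon\to0$ and $\kappa\to\kappa_\infty$.
\end{proof}

\section{The lapse-shift system}\label{sec:system}

From now on, $m$ denotes the Schwarzschild--de Sitter mass parameter. The next proposition replaces an initial data set by Riemannian metrics.

\begin{proposition}\label{prop:reduction}
There are $\rho\in(0,\frac14)$ and $b$, depending only on $n$, with the following property. Let $0<\kappa\leq\rho^2$ and $|m|\leq\rho^n$. Let $(M,g,k)$ be an initial data set whose boundary $\{r=1\}$ has a neighbourhood $[\rho,1]\times S^{n-1}$ on which
\[
g=(1-\kappa r^2-2mr^{2-n})^{-1}dr^2+r^2g_{S^{n-1}},\qquad k=0.
\]
Let $e\geq0$ be a smooth function, vanishing on this annulus, such that
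\[
\mu-|J|+e\geq\Lambda:=\tfrac12n(n-1)\kappa.
\]
There is $C_1$, depending only on a bound for $|k|$ and a bi-Lipschitz bound for $g$ relative to a fixed metric on $M$, such that the following holds if $C_1\|e\|_{L^n}\leq\rho$. There are metrics $g_j$ on $M$ and numbers $\lambda_j\to\lambda\in(0,1]$ such that:
\begin{itemize}
\item[(i)] The $(M,g_j)$ are $b$-collared fill-ins with bounded volumes.
\item[(ii)] We have $R_{g_j}\geq2\lambda_j\Lambda$ within $g_j$-distance $T_j$ of $\Sigma$, where $T_j\to\infty$.
\item[(iii)] We have $\liminf_j\int_\Sigma H_{g_j}\geq\int_\Sigma H+(1-\lambda)\rho-C_1\|e\|_{L^n}$.
\end{itemize}
\end{proposition}

\subsection{The curvature identities}

Given functions $u>0$ and $f$ on $M$, define $\phi>0$ by $u^2=\phi^2+\phi^4|df|^2$. This makes $\phi$ a smooth function of $(u,df)$. Put
\[
Y=\phi^2\nabla f,\qquad \psi=\log\phi,\qquad W=u/\phi,\qquad \bar g=g+\phi^2df\otimes df.
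\]
Then $u^2=\phi^2+|Y|^2$ and $\phi\,dv_{\bar g}=u\,dv_g$. Unmarked operators refer to $g$. Define
\[
\cL\xi=(\phi^2+2|Y|^2)\Delta\xi-2\nabla^2\xi(Y,Y)+2u\langle du,d\xi\rangle.
\]

\begin{lemma}\label{lem:identities}
We have
\begin{align}
\cL f&=(1+2|Y|^2/\phi^2)\dv Y,\label{eq:Lf}\\
\cL\psi&=u\Delta u+|du|^2-|\nabla Y|^2-\Ric(Y,Y)-Y(\dv Y)+2Y(\psi)\dv Y.\label{eq:Lpsi}
\end{align}
On an open set where $\dv Y=u\tr k$, we have
\begin{equation}\label{eq:scalar}
R_{\bar g}-\frac{2\Delta_{\bar g}\phi}\phi=2\Bigl(\mu-\frac{J(Y)}u\Bigr)+|k-h|^2-\frac2u\dv\bigl(\nabla u-k(Y)\bigr),
\end{equation}
where $h=(2u)^{-1}L_Yg$. If $u=1$, $f=0$, and $\dv Y=0$ on $\Sigma$, then
\begin{equation}\label{eq:bdry}
\partial_\nu\psi=W^2(H+\partial_\nu u)-H,\qquad H_{\bar g}+\partial_{\bar\nu}\psi=W(H+\partial_\nu u),
\end{equation}
where $\bar\nu$ is the outward unit normal for $\bar g$.
\end{lemma}

\begin{proof}
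Differentiating the definition of $\phi$ gives $u\,du=(\phi^2+2|Y|^2)d\psi+\phi^2\nabla^2f(Y,\cdot)$. Substituting this into $\dv Y=\phi^2\Delta f+2Y(\psi)$ proves \eqref{eq:Lf}.

Since $\nabla_iY_j-\nabla_jY_i=2(\psi_iY_j-\psi_jY_i)$, commuting derivatives gives
\begin{align*}
\tfrac12\Delta|Y|^2={}&|\nabla Y|^2+\Ric(Y,Y)+Y(\dv Y)+2|Y|^2\Delta\psi-2\nabla^2\psi(Y,Y)\\
&+\langle d\psi,d|Y|^2\rangle-2Y(\psi)\dv Y.
\end{align*}
Inserting $|Y|^2=u^2-e^{2\psi}$ in the two terms where $|Y|^2$ is differentiated proves \eqref{eq:Lpsi}.

The left side of \eqref{eq:scalar} is the scalar curvature $\mathbf R$ of the static metric
\[
\bar g-\phi^2(dt+df)^2=-u^2dt^2+g(dx-Ydt,\ dx-Ydt).
\]
The slices of constant $t$ have metric $g$ and second fundamental form $h$. The ADM decomposition gives
\[
u\mathbf R=u\bigl(R_g+|h|^2-(\tr h)^2\bigr)+2\dv\bigl((\tr h)Y-\nabla u\bigr).
\]
Now use $\tr h=\tr k$, the definition of $\mu$, and
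\[
u\langle k-(\tr k)g,h\rangle=\dv\bigl(k(Y)-(\tr k)Y\bigr)-J(Y).
\]
This proves \eqref{eq:scalar}.

On $\Sigma$, the field $Y$ is normal, so $\dv Y=0$ gives $\frac12\partial_\nu|Y|^2=-H|Y|^2$. Hence $\phi^2\partial_\nu\psi=\partial_\nu u+H(1-\phi^2)$. Together with $\phi=1/W$, $\bar\nu=\nu/W$, and $H_{\bar g}=H/W$, this proves \eqref{eq:bdry}.
\end{proof}

\subsection{Existence of a solution}

Assume the hypotheses of Proposition~\ref{prop:reduction}. Put $a=2/(n-1)\leq1$. Fix a smooth function $S:\R\to[0,\Lambda]$ such that
\[
S(G)=0\ \text{ for }G\leq\tfrac14,\qquad S(G)\leq\Lambda\frac{G^a-1}{G-1}\ \text{ for }G>0,
\]
with equality in the second relation for $G\geq\frac12$. Then, for $G>0$,
\begin{equation}\label{eq:S}
(G-1)S(G)\geq\Lambda(G^a-1),\qquad GS(G)\leq\Lambda G^a.
\end{equation}

Let $\delta>0$ be small, and put $L=\delta^{-7/4}$. Let $\Theta$ be a smooth odd nondecreasing function which vanishes on $[-L,L]$ and equals $1+\sup|\tr k|$ on $[L+1,\infty)$. Let $F_0:(0,\infty)\to[0,C_0]$ be smooth, equal to $C_0$ on $(0,\delta]$ and to zero on $[2\delta,\infty)$. The constant $C_0$ is chosen in Step~3 below and does not depend on $\delta$.

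We look for $(u,f,z)$ satisfying
\begin{align}
\dv Y&=u\bigl(\tr k+\Theta(f)\bigr),&f|_\Sigma&=0,\label{eq:E1}\\
\dv\bigl(\nabla u-k(Y)\bigr)&=-Fu,&u|_\Sigma&=1,\label{eq:E2}\\
\dv_{\bar g}(\phi^2\nabla_{\bar g}z)&=S(G)\phi^2z,&z|_\Sigma&=\min(W,2),\label{eq:E3}
\end{align}
where
\[
G=\phi z,\qquad F=\lambda GS(G)+e+F_0(\phi),\qquad \lambda=\frac\rho{\max\{\rho,\int_MGS(G)u\}}.
\]

\begin{lemma}\label{lem:existence}
Let $\rho_1,\eta\in(0,\frac18)$. If $\rho$ is small in terms of $n,\rho_1,\eta$, and $\delta$ is small in terms of all the data, then \eqref{eq:E1}--\eqref{eq:E3} has a solution such that:
\begin{itemize}
\item[(i)] We have $\phi\geq\delta$, $c\leq u\leq C$, and $c\leq z\leq2$, with $c>0$ and $C$ independent of $\delta$.
\item[(ii)] We have $\int eu\leq C_1\|e\|_{L^n}$, and $\int F_0(\phi)u\to0$ as $\delta\to0$.
\item[(iii)] We have $|u-1|+|du|\leq\eta$ on $\{r\geq\rho_1\}$.
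\end{itemize}
The solution is smooth in the interior, and $u$ and $f$ are $C^2$ up to the boundary.
\end{lemma}

\begin{proof}
We use the Leray--Schauder theorem \cite[Theorem~11.6]{GT} for $(\log u,f,z)$ in $C^{1,1/2}\times C^{1,1/2}\times C^0$. Given such a triple, we solve three linear Dirichlet problems in turn.
\begin{itemize}
\item Write \eqref{eq:E1} in the form \eqref{eq:Lf}, and freeze its coefficients and right side. This gives $f'\in C^{2,1/2}$.
\item Compute $Y'$ from $(u,f')$, and solve $\dv(\nabla u'-u'k(Y')/u)=-Fu$ with $u'|_\Sigma=1$. The adjoint operator satisfies the maximum principle. So $u'$ exists, is positive, and lies in every $W^{2,p}$.
\item Solve \eqref{eq:E3} with the given $S(G)$, and with the other coefficients and the boundary values computed from $(u,f')$. This gives a H\"older continuous $z'$.
\end{itemize}
This defines a continuous compact map. We deform it to a constant map in two stages: first we scale $k$ and $\Theta$ to zero, and then we scale $F$ and $S$ to zero. Fixed points have the stated regularity by bootstrapping. The following estimates hold for all fixed points along the homotopy. During the second stage, $f=0$ and $\phi=u\geq1$, so Step~3 is not needed there.

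\step1 The maximum principle gives $|f|\leq L+1$ and $0<z\leq2$. Multiplying \eqref{eq:E1} by $f$ gives $\int\phi^2|df|^2\leq CL\int u$. Since $u\leq\phi+\phi^2|df|$, it follows that
\begin{equation}\label{eq:floor}
\int_{\{\phi\leq2\delta\}}u\leq C\delta\sqrt L\Bigl(1+\int_Mu\Bigr)=C\delta^{1/8}\Bigl(1+\int_Mu\Bigr).
\end{equation}

Equation \eqref{eq:E2} has the form $\dv(\nabla u-u\mathbf b)=-Fu$ with $|\mathbf b|\leq|k|$. Fix $q$ with $\frac n{n-1}<q<\frac n{n-2}$. Its conjugate exponent $q'$ exceeds $n/2$. If $-\Delta\xi-\mathbf b(\xi)=\chi$ and $\xi|_\Sigma=0$, then
\[
\sup|\xi|+\|d\xi\|_{L^2}\leq C\|\chi\|_{L^{q'}},\qquad \int_Mu\chi=\int_M\xi Fu-\int_\Sigma\partial_\nu\xi;
\]
see \cite[Theorem~8.16]{GT}. Hence $\|u\|_{L^q}\leq C(1+\int Fu)$, with a constant of the kind allowed for $C_1$. We choose $C_1$ so that $\int eu\leq\frac12C_1\|e\|_{L^n}(1+\int Fu)$.

By definition, $\lambda\int GS(G)u\leq\rho$. Together with \eqref{eq:floor}, this gives
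\begin{equation}\label{eq:flux}
\int_MFu\leq2\rho
\end{equation}
for small $\delta$, and it proves (ii).

By \eqref{eq:S} and $G\leq2u$, we have $F\leq C(1+u^a)$. So $F$ is bounded in $L^{q/a}$, where $q/a>n/2$. Moser iteration and the weak Harnack inequality give $c\leq u\leq C$. By \eqref{eq:floor}, $F_0(\phi)\to0$ in $L^{2n}$. Finally, $S(G)=0$ wherever $z\leq(4\sup u)^{-1}$, so the minimum principle gives $z\geq c$.

\step2 We prove (iii). Otherwise there is a sequence of counterexamples with $\rho\to0$ and $\|F_0(\phi)\|_{L^{2n}}\leq\rho$. The metrics on the annuli converge to the Euclidean metric on $B\setminus\{0\}$. On the annuli,
\[
-\Delta u=Fu,\qquad 0\leq F\leq2\Lambda u^a+F_0(\phi).
\]
By \eqref{eq:E2} and \eqref{eq:flux}, the flux of $u$ through each coordinate sphere is at most $2\rho$ in absolute value. So the spherical means of $u$ tend to $1$.

Thus $u$ and $\Delta u$ are locally bounded in $L^1$. As in Step~1, $u$ is then locally bounded in $L^q$, and hence in $L^\infty$, up to $\partial B$. It follows that $F\to0$ locally in $L^{2n}$. A subsequence of $u$ converges locally in $C^1$ to a nonnegative harmonic function on $B\setminus\{0\}$ with boundary value $1$ and zero flux. By B\^ocher's theorem, this function is $1$, a contradiction.

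\step3 We show that $\phi\geq\delta$. At a minimum of $\phi$ on $\Sigma$ we have $\partial_\nu\psi\leq0$. Then \eqref{eq:bdry} and (iii) give $W^2\leq2$, so $\phi\geq1/\sqrt2$.

At an interior minimum, $d\psi=0$ and $\cL\psi\geq0$. There $\nabla Y$ is symmetric, and $u\nabla u=\nabla_YY$. Since $|Y|<u$ and $|\dv Y|\leq Cu$, decomposing $\nabla Y$ into its trace and trace-free parts gives
\[
|du|^2\leq\frac{n-1}n|\nabla Y|^2+Cu(u+|\nabla Y|).
\]
Equations \eqref{eq:E1} and \eqref{eq:E2}, together with $Y(\Theta(f))\geq0$, give
\[
u\Delta u-Y(\dv Y)\leq Cu(u+|\nabla Y|+|du|)-Fu^2.
\]
By \eqref{eq:Lpsi},
\[
0\leq\cL\psi\leq-\frac1n|\nabla Y|^2+Cu(u+|\nabla Y|)-Fu^2\leq(C_2-F)u^2,
\]
where $C_2$ depends only on $(M,g,k)$. Take $C_0=C_2+1$. Then $F<C_0$ at the minimum, so $\phi>\delta$.

\step4 We now have $|df|\leq C\delta^{-2}$. Thus, for fixed $\delta$, \eqref{eq:E1} is a uniformly elliptic equation in divergence form with bounded right side. The De Giorgi estimate for \eqref{eq:E2} bounds $u$ in a H\"older space. By \cite[Theorem~1]{Lieberman}, $f$ is bounded in $C^{1,\gamma}$ for some $\gamma>0$. Linear estimates then bound $u$ in $C^{1,\gamma}$, $f$ in $C^{2,\gamma}$, and $u$ in every $W^{2,p}$. These are the bounds needed for the fixed point theorem.
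\end{proof}

\subsection{The comparison metric}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
Take the solutions given by Lemma~\ref{lem:existence}. We fix the dimensional constants $\rho_1$ and $\eta$ during the proof, and define
\[
\hat g=G^a\bar g.
\]

\step1 We first show that $f$ is small near $\Sigma$. Put
\[
s(r)=\bigl((r/\rho_1)^{1/4}-1\bigr)^{-1},\qquad \mathfrak b(r)=\int_r^1s.
\]
Then $-s'=s(1+s)/(4r)$, and $\mathfrak b\to\infty$ as $r\downarrow\rho_1$. Suppose that $f-\mathfrak b$ has a positive maximum on $\{r>\rho_1\}$. At that point, $df=d\mathfrak b$ and $\cL\mathfrak b\geq\cL f\geq0$.

On the other hand, $Y$ is radial there, $\phi^2+2|Y|^2\geq u^2$, and
\[
u^2/\phi^2\geq\max\{1,u|df|\}\geq(1+s)/3.
\]
For small $\eta$ and $\rho$, Lemma~\ref{lem:existence}(iii) gives
\[
\cL\mathfrak b\leq\frac54\phi^2|s'|-\frac{u^2s}r\leq\phi^2\frac{s(1+s)}r\Bigl(\frac5{16}-\frac13\Bigr)<0,
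\]
a contradiction. The same argument applies to $-f$. Hence $|f|\leq C(n)\rho_1^{1/4}\leq1$ on $\{r\geq\frac14\}$ for small $\rho_1$.

\step2 In this step, constants depend only on $n$. On $\{r\geq\frac14\}$ we have $\dv Y=0$ and $\Delta u\leq0$. By \eqref{eq:Lf} and \eqref{eq:Lpsi}, the function $v=f^2-\psi$ satisfies
\[
\cL v\geq2|Y|^2/\phi^2-C\geq ce^{2v}-C.
\]
The coefficients of $\cL$ are bounded. Let $\chi(r)$ be a cutoff function which is positive exactly for $r>\frac14$ and equals $1$ for $r\geq\frac12$. At an interior maximum of $v+\log\chi$, we obtain $\chi^2e^{2v}\leq C$. At a maximum on $\Sigma$ we have $\partial_\nu\psi\leq0$, so $W^2\leq2$ by \eqref{eq:bdry}. Hence $\phi\geq c$ on $\{r\geq\frac12\}$.

In that region, $F_0(\phi)=0$ and all three equations are uniformly elliptic. The estimates used in Step~4 of Lemma~\ref{lem:existence}, followed by Schauder estimates, bound $f$ in $C^{3,\gamma}$ and $u$ in $C^{2,\gamma}$ on $\{r\geq\frac34\}$. By Step~1 and interpolation, $W-1$ is as small as we wish in $C^2$ when $\rho_1$ is small.

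In particular, $z=W$ and $G=1$ on $\Sigma$. So the solution is smooth up to the boundary, and $\hat g$ induces the round metric on $\Sigma$. Boundary estimates bound $z$ in $C^1$ near $\Sigma$. Moreover, $z\leq\max_\Sigma W$, and $z$ is a subsolution of $\dv_{\bar g}(\phi^2\nabla_{\bar g}\,\cdot\,)=0$. Comparison on $\{r\geq\frac34\}$ therefore gives $\partial_{\bar\nu}\log z\geq-\frac12$ for small $\rho_1$. By \eqref{eq:bdry},
\begin{equation}\label{eq:Hhat}
H_{\hat g}=H_{\bar g}+\partial_{\bar\nu}\log G=W(H+\partial_\nu u)+\partial_{\bar\nu}\log z\geq1.
\end{equation}
Thus $(M,\hat g)$ is a $b$-collared fill-in with $b=b(n)$. Its volume is $\int G^{a/2}zu\,dv_g$, which is bounded independently of $\delta$. This proves (i).

\step3 The conformal transformation law and \eqref{eq:E3} give
\[
G^aR_{\hat g}=R_{\bar g}-\frac{2\Delta_{\bar g}G}G+\frac n{n-1}|d\log G|_{\bar g}^2\geq R_{\bar g}-\frac{2\Delta_{\bar g}\phi}\phi-2S(G).
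\]
On $\{|f|<L\}$ we can apply \eqref{eq:scalar}. Since $|Y|<u$, the energy condition and \eqref{eq:S} give
\begin{align*}
\tfrac12G^aR_{\hat g}&\geq\Lambda+\lambda GS(G)-S(G)\\
&=(1-\lambda)\bigl(\Lambda-S(G)\bigr)+\lambda\bigl(\Lambda+(G-1)S(G)\bigr)\geq\lambda\Lambda G^a.
\end{align*}
Since $\phi\geq\delta$ and $z\geq c$, we have $\hat g\geq c\,\delta^3df\otimes df$. So the set $\{|f|\geq L\}$ has $\hat g$-distance at least $c\,\delta^{3/2}L=c\,\delta^{-1/4}$ from $\Sigma$. The numbers $\lambda$ are bounded away from zero because $u\leq C$. Choosing $\delta_j\to0$ along which they converge proves (ii).

\step4 On $\Sigma$ we have $z=W=1/\phi\geq1$. By \eqref{eq:Hhat}, \eqref{eq:E2}, and \eqref{eq:E3},
\begin{align*}
\int_\Sigma H_{\hat g}\geq\int_\Sigma\frac{H_{\hat g}}W&=\int_\Sigma\bigl(H+\partial_\nu u+\phi^2\partial_{\bar\nu}z\bigr)\\
&=\int_\Sigma H+\int_M\bigl(GS(G)-F\bigr)u\\
&\geq\int_\Sigma H+(1-\lambda)\rho-\int_M\bigl(e+F_0(\phi)\bigr)u.
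\end{align*}
The last line uses the definition of $\lambda$. Lemma~\ref{lem:existence}(ii) now gives (iii).
\end{proof}

\section{The de Sitter inequality}\label{sec:main}

\subsection{The fill-in inequality}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Take $\rho$ and $b$ from Proposition~\ref{prop:reduction}, and $\kappa_0$ from Theorem~\ref{thm:riem}. Choose $0<\kappa_1\leq\min\{\kappa_0,\rho^2\}$ with $(n-1)|S^{n-1}|\kappa_1\leq\rho$, and put $r_n=\rho\sqrt{\kappa_1}/2$. Rescale the data so that $\Sigma$ has radius $\rho/2$. The energy condition becomes $\mu\geq|J|+\frac12n(n-1)\kappa$, where $\kappa=(2r/\rho)^2\leq\kappa_1$.

Suppose that the asserted inequality fails. Consider the rescaled Schwarzschild--de Sitter metric with $V_m^2=1-\kappa r^2-2mr^{2-n}$, and put $H_m=2(n-1)V_m(\rho/2)/\rho$. We can choose $-\rho^n\leq m<0$ so that
\[
|\bH|-|\omega|\geq H_m\quad\text{on }\Sigma.
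\]
In this spacetime, choose a spacelike graph $M^+$ over $[\rho/2,1]\times S^{n-1}$ with the following properties. It has $t=0$ at $r=\rho/2$ and for $r\geq\rho$, and along its inner boundary it is boosted through the angle $\vartheta$. Along that boundary,
\[
H^+=H_m\cosh\vartheta,\qquad \tr_\Sigma k^+=H_m\sinh\vartheta,\qquad k^+(\nu,\cdot)|_{T\Sigma}=d\vartheta.
\]
Glue $M^+$ to $M^-=M$, and write $\pi^\pm=k^\pm(\nu)-(\tr k^\pm)\nu$. Then
\[
H^--H^+=(|\bH|-H_m)\cosh\vartheta\geq\sqrt{(|\bH|-H_m)^2\sinh^2\vartheta+|\omega|^2}=|\pi^+-\pi^-|.
\]

Smooth the metric as in Step~3 of Lemma~\ref{lem:form}, with $t$ now the Fermi coordinate, and put $k_\epsilon=k^-+\varpi'(t/\epsilon)(k^+-k^-)$. On the strip $\{|t|\leq\epsilon\}$,
\[
J_\epsilon=\epsilon^{-1}\varpi''(t/\epsilon)(\pi^+-\pi^-)+O(1).
\]
By \eqref{eq:corner}, $\mu_\epsilon-|J_\epsilon|\geq-C$ on the strip. Thus Proposition~\ref{prop:reduction} applies, with $C_1$ independent of $\epsilon$ and with $\|e\|_{L^n}\to0$. Theorem~\ref{thm:riem} gives
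\[
(n-1)\sqrt{1-\kappa-2m}\,|S^{n-1}|+(1-\lambda)\rho-C_1\|e\|_{L^n}\leq(n-1)\sqrt{1-\lambda\kappa}\,|S^{n-1}|.
\]
We have $\sqrt{1-\lambda\kappa}\leq\sqrt{1-\kappa}+(1-\lambda)\kappa$, so the terms containing $1-\lambda$ can be dropped by the choice of $\kappa_1$. Letting $\epsilon\to0$ gives $m\geq0$, a contradiction.
\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
On $\Sigma$ we have $|\bH|=(n-1)V_m(r_0)/r_0$ and $\omega=0$. So Theorem~\ref{thm:fill} gives $m\geq0$. If the data embed in de Sitter space, the Gauss equation for a plane tangent to $\Sigma$ gives $1+2mr_0^{-n}=1$, so $m=0$.

Now suppose that $m=0$. Extend $M$ within de Sitter space to a slightly larger data set $M'$, bounded by a symmetry sphere of radius $r'<r_n$. The first step below is a multiplier argument of the kind developed in \cite{HL}.

\step1 Fix a smooth family of data on $M'$, starting at $(g,k)$, which near $\partial M'$ is induced on the same coordinate hypersurface by the Schwarzschild--de Sitter metric of mass $-s$. Add $s(\dot g,\dot k)$, where $(\dot g,\dot k)$ is smooth with compact support in the interior. Call the result $(g_s,k_s)$. On the closed unit ball bundle of $(M',g)$, define
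\[
\mathcal C_s(v)=\mu_s-\tfrac12n(n-1)-J_s\bigl((g^{-1}g_s)^{-1/2}v\bigr).
\]
Condition \eqref{eq:dec} for $(g_s,k_s)$ means $\mathcal C_s\geq0$. Let $\mathcal Z$ be the zero set of $\mathcal C_0$, and let $\dot{\mathcal C}$ be the derivative at $s=0$.

Suppose that $\dot{\mathcal C}>-1$ on $\mathcal Z$. Then $\mathcal C_s\geq-s$ for small $s>0$. After rescaling, Theorem~\ref{thm:fill} gives
\[
(r')^{-2}-1+2s(r')^{-n}\leq(r')^{-2}-1+\frac{2s}{n(n-1)},
\]
which is false. Hence the affine subspace of $C(\mathcal Z)$ formed by the functions $\dot{\mathcal C}$ misses the open convex set of functions greater than $-1$.

By the Hahn--Banach theorem, there is a probability measure on $\mathcal Z$ against which every $\dot{\mathcal C}$ has the same negative integral. Since $\dot{\mathcal C}$ vanishes near $\partial M'$, this measure charges the interior. Let $u$ be its projection to the interior of $M'$, and let $Y$ be the projection of its first moment. Then $u\neq0$, and
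\begin{equation}\label{eq:slack}
|Y|\leq u,\qquad u\bigl(\mu-\tfrac12n(n-1)\bigr)=J(Y).
\end{equation}
For all compactly supported variations, we have
\[
\int u\,\dot\mu-\dot J(Y)+\tfrac12J(g^{-1}\dot g\,Y)=0.
\]
The variations of $k$ give $L_Yg=2uk$. The variations of $g$ express $\nabla^2u$ linearly in terms of $(u,Y,\nabla Y)$, with smooth coefficients. So the one-jet of $(u,Y)$ is parallel for a smooth linear connection. It is therefore smooth and nowhere zero. At a zero of $u$, the inequality $|Y|\leq u$ would force the whole one-jet to vanish. Hence $u>0$.

\step2 On the product of $\R$ with the interior of $M'$, consider
\[
\mathbf g=-u^2dt^2+g(dx-Ydt,\ dx-Ydt).
\]
This Lorentzian metric induces $(g,k)$ on $\{t=0\}$, and $K=\partial_t$ is a causal Killing field. Where $K$ is timelike, \eqref{eq:dec} and \eqref{eq:slack} give $\mu=\frac12n(n-1)$ and $J=0$. These identities also hold near $\partial M'$. On any open set where they hold, the equations of Step~1 are the Killing initial data equations, and so $\Ric_{\mathbf g}=n\mathbf g$ \cite{BC,Moncrief}. By uniqueness for the Einstein equations, $\mathbf g$ has constant curvature one near $\partial M'$.

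Let $\mathcal U$ be the component, containing that region, of the interior of the set where $\mathbf g$ has constant curvature one. Add to the tangent bundle a trivial line spanned by a unit spacelike vector $X$. Define a skew endomorphism $\mathbf A$ by
\[
\mathbf AX=K,\qquad \mathbf Av=\nabla_vK-\mathbf g(K,v)X.
\]
Locally on $\mathcal U$, identify the spacetime with de Sitter space in $\R^{1,n+1}$. Then $X$ is the position vector, and $\mathbf A$ is the constant element of $\mathfrak{so}(1,n+1)$ which generates $K$. So the eigenvalues of $\mathbf A$ are constant on $\overline{\mathcal U}$.

The field $K$ is timelike somewhere in $\mathcal U$. Otherwise $\mathbf A^2=0$, which forces $\mathbf A=0$ in Lorentzian signature. At a point where $\mathbf AX$ is timelike, $\mathbf A$ annihilates no nonzero causal vector. Hence $\mathbf A$ has a nonzero real eigenvalue, and its kernel is spacelike throughout $\overline{\mathcal U}$.

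If $K$ were null at a point of $\overline{\mathcal U}$, the function $\mathbf g(K,K)\leq0$ would have a maximum there. Then $\nabla_KK=0$ and $\mathbf AK=0$, which is impossible. Thus $K$ is timelike on $\overline{\mathcal U}$.

Near each point of $\overline{\mathcal U}$, the metric $\mathbf g$ is therefore a stationary Einstein metric. In harmonic coordinates adapted to $K$, it solves an analytic elliptic system and is analytic \cite{MzH}. It follows that $\mathcal U$ is closed. So $\mathbf g$ has constant curvature one everywhere.

\step3 Let $\mathbf A_0$ be the part of $\mathbf A$ acting on the Lorentzian plane spanned by its eigenvectors with nonzero real eigenvalues. The Killing field $\mathbf A_0X$ is globally defined. It is timelike, because $\mathbf AX-\mathbf A_0X$ is orthogonal to it and has nonnegative square. After normalization, it is locally the static Killing field of de Sitter space. Projection along it gives $M$ a metric $\bar g$ which is locally isometric to the open unit hemisphere. The length $V$ of the field is locally the height function.

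Near $\Sigma$, the development into de Sitter space is single valued, and it maps $\Sigma$ to an acausal sphere. So $\Sigma$ projects to an embedded sphere, which bounds a compact domain $D$ in the hemisphere. The function $V$ has no interior minimum. Looking at its minimum on $\Sigma$ shows that a collar of $\Sigma$ in $M$ projects into $D$.

Gluing $S^n\setminus D$ to $(M,\bar g)$ now gives a closed manifold of constant curvature one with volume greater than $|S^n|/2$. This manifold is $S^n$, and so $(M,\bar g)$ is isometric to $D$. In particular, $M$ is simply connected. It therefore develops globally into de Sitter space as a spacelike graph over $D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
Slightly enlarge the geodesic ball, and apply Theorem~\ref{thm:mass} to the part of $M$ inside its boundary sphere. Near that sphere, the resulting embedding agrees with the standard one up to an isometry of de Sitter space. Hence $M$ immerses as a closed spacelike hypersurface. Its projection to the factor $S^n$ of de Sitter space is a covering, so $M$ is an entire spacelike graph and thus a Cauchy hypersurface.
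\end{proof}

\end{document}
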